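\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\Zz{{\mathbb Z}}
\def\Rr{{\mathbb R}}
\def\Cc{{\mathbb C}}
\def\RP{{\mathbb R}P}
\def\DD{{\mathcal D}}
\def\FF{{\mathcal F}}
\def\tr{\mathrm{tr}}
\def\Sq{\mathrm{Sq}}
\def\geq{\geqslant}
\def\leq{\leqslant}

\begin{document}

\title[Embeddings of parallelizable manifolds]{The geometric Hopf invariant and embeddings of parallelizable manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A parallelizable $n$-manifold immerses in $\Rr^{n+1}$, and a conjecture attributed to Hirsch asserts that it embeds in Euclidean space of dimension about $3n/2$. We show that for every constant $c$ there are closed, simply connected, parallelizable $n$-manifolds with no embedding, even a topological one, in dimension $3n/2+c$. The obstruction is the geometric Hopf invariant of the fundamental class. It is constructed by means of the Morava $K$-theories and detected by the toral class in the complex bordism of an elementary abelian $2$-group.
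\end{abstract}

\maketitle

\section*{Introduction}

By a theorem of Hirsch \cite{Hirsch}, a parallelizable manifold $M$ of dimension $n$ immerses in $\Rr^{n+1}$. Much less is known about the number of further dimensions needed to remove the double points. A conjecture usually attributed to Hirsch predicts that $M$ embeds in $\Rr^q$ with $q$ about $3n/2$; see the surveys \cite{Gitler,Rees}. This is where generic triple points disappear and Haefliger's metastable range $2q\geq 3(n+1)$ begins \cite{Haefliger}. In that range Crabb and Ranicki \cite{CR} identified the obstruction to removing the double points of an immersion with the geometric Hopf invariant of its Umkehr map. So the conjecture says, in effect, that a parallelizable manifold always has an immersion for which this invariant vanishes.

De Sapio \cite{DeSapio} embedded an $r$-connected stably parallelizable $n$-manifold in $\Rr^{2n-2r-1}$ for $r<[n/4]$, with a possible exception when $n\equiv 6$ mod $8$. This confirms the conjecture, up to a small constant, when the connectivity is about $n/4$. Non-embedding results for (stably) parallelizable manifolds go back to Hsiang and Szczarba \cite{HS}; see also \cite{ACR}. We know of no earlier one in the metastable range.

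We shall prove that the conjecture is false, whatever additive constant is allowed. For each $d\geq 0$ and each large power $m$ of $2$ there is a closed parallelizable manifold of dimension $n=4m-d$ which does not embed in Euclidean space of dimension
$$
n+2m-35~=~3n/2+d/2-35 .
$$
Its connectivity falls short of $n/4$ by an amount depending only on $d$.

The construction starts from a double point class, built from a real projective space, which obstructs embedding up to dimension about $3n/2$. We then lower the dimension of the manifold while keeping the codimension fixed. This requires a stable homotopy class $\gamma$ whose equivariant square is highly divisible by the Euler class of the sign representation, but which is not so divisible that the obstruction is lost. We take $\gamma$ to be a toral class in $v_\ell^{-1}MU$-homology. Its square is divisible about $\ell$ times, because each of its circle factors vanishes in each of the Morava $K$-theories $K(0),\dots,K(\ell)$. The obstruction survives because the toral class of rank $\ell$ is non-zero.

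Section 1 recalls the quadratic construction and the obstruction to an embedding. In Section 2 we state the non-embedding theorem and reduce it to a statement in homotopy theory. The projective space class is constructed in Section 3. Section 4 contains the division theorem. Divisibility of this kind is the subject of Mahowald's root invariant and of Jones's form of the Kahn--Priddy theorem \cite{Jones}, and the combinatorial lemma that we use is a version of one of B\'ar\'any, Shlosman and Sz\H{u}cs \cite{BSS}. Section 5 defines the characteristic number which detects the obstruction; it relies on the solution of the Conner--Floyd conjecture \cite{RW,Mitchell,JW}. The proof is completed in Section 6 by a metastable desuspension, in the manner of Klein \cite{KleinModuli}. An Appendix extracts what we need from Mahowald's construction \cite{Mahowald} of the elements $\eta_j$.

We write $G$ for the group $\Zz/2$ and $L$ for its sign representation. The sphere bundle, disc bundle and Thom spectrum of a bundle $\xi$ over $B$ are $S(\xi)$, $D(\xi)$ and $B^\xi$. Infinite real projective space is $P$, its Hopf line bundle is $\lambda$, and $P_k=P^{k\lambda}$ for $k\in\Zz$, so that $P_1=P$. A pointed space is identified with its suspension spectrum, and $\pi_*$ always means stable homotopy. Ordinary cohomology is reduced and has coefficients in $\Zz/2$, and $x$ generates $H^1(P)$. A spectrum is $r$-connective if its homotopy vanishes below degree $r$. Equivariant spectra are genuine $G$-spectra, as in \cite{HHR}. A \emph{Borel map} $Y\to Y'$ is a $G$-map $EG_+\wedge Y\to Y'$.

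\section{A review of the quadratic construction}

The homotopy orbits, fixed points and geometric fixed points of a $G$-spectrum $Y$ form a cofibre sequence
$$
Y_{hG}\xrightarrow{\ \tr\ }Y^G\xrightarrow{\ \rho\ }\Phi Y\xrightarrow{\ \partial\ }\Sigma Y_{hG}.
$$
We call $Y$ \emph{free} if $\Phi Y$ is contractible. In that case $\tr$ is the Adams isomorphism \cite{Adams}.

The Euler class $a:S^0\to S^L$ induces an equivalence on $\Phi$, and it is null on any induced spectrum $G_+\wedge Y$. As $\Phi Y$ is the colimit of the spectra $(S^{kL}\wedge Y)^G$, two classes with the same image under $\rho$ agree after multiplication by a power of $a$.

\begin{lem}\label{boundary}
Let $Y'\to Y\to F$ be a cofibre sequence with $F$ free, and let $z\in\pi_n(Y^G)$. Regard $\rho z$ as an element of $\pi_n(\Phi Y')$. Then $\partial\rho z$ is, up to sign, the image of $z$ under $Y^G\to F^G\simeq F_{hG}\to\Sigma Y'_{hG}$.
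\end{lem}

This is a diagram chase in the cofibre sequences of $Y'$, $Y$ and $F$.

For a spectrum $A$ let $NA=A\wedge A$ be the norm, with $G$ interchanging the factors. Then $\Phi NA=A$. For $k\in\Zz$ put
$$
\DD^k(A)=(S^{kL}\wedge NA)_{hG},\qquad \FF^k(A)=(S^{kL}\wedge NA)^G .
$$
These functors preserve filtered colimits, and there is a cofibre sequence
\begin{equation}\label{seq}
\DD^k(A)\xrightarrow{\ \tr\ }\FF^k(A)\xrightarrow{\ \rho\ }A\xrightarrow{\ \partial\ }\Sigma\DD^k(A).
\end{equation}
Multiplication by $a$ raises $k$ by one. We have $\DD^k(\Sigma A)=\Sigma\DD^{k+1}(A)$, and $\DD^k(A)$ is $(2r+k)$-connective if $A$ is $r$-connective. There are products
$$
\FF^k(A)\wedge\FF^l(B)\to\FF^{k+l}(A\wedge B),\qquad
\DD^k(A)\wedge\FF^l(B)\to\DD^{k+l}(A\wedge B).
$$
A class $y\in\pi_n(A)$ has a square $N(y)\in\pi_n\FF^{-n}(A)$, with $\rho N(y)=y$.

We also write $a$ for the generator of $H^1(BG)$, and we suppress the Thom class of $kL$. A class $u\in H^*(A)$ then has an external square $u^{(2)}\in H^*\DD^k(A)$. If $A$ is a space, the restriction of $u^{(2)}$ to the diagonal is $\sum_j a^{|u|-j}\Sq^ju$. For a finite spectrum $A$ and $k=0$ the boundary in \eqref{seq} satisfies
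\begin{equation}\label{singer}
\partial^*(a^iu^{(2)})=\Sq^{|u|+i+1}u .
\end{equation}
Indeed, if $\Sigma^sA$ is a space, with $s\geq 1$, its diagonal is a map $S^{-sL}\wedge A\to NA$ inducing an equivalence on $\Phi$. So $\partial$ factors through $\Sigma P_{-s}\wedge A$, and $\partial^*$ extracts the coefficient of $a^{-1}$.

\begin{defn}
Suppose that $A$ is $r$-connective with a single $r$-cell, and let $u\in H^r(A)$ be the non-zero class. The \emph{stem} of $z\in\pi_p\DD^k(A)$ is $i=p-k-2r$. We call $z$ \emph{essential} if $i\geq 0$ and $\langle a^iu^{(2)},z\rangle=1$.
\end{defn}

If $z$ is essential of stem $i\geq1$, then $az$ is essential of stem $i-1$. Suspension of $A$, maps of degree one on the bottom cell, and multiplication by the square of the bottom cell of another spectrum all preserve the stem and the property of being essential.

Now let $X$ be a pointed space. The diagonal $\Delta:X\to\FF^0(X)$ splits \eqref{seq}, so that $\FF^0(X)=X\vee\DD^0(X)$. The \emph{geometric Hopf invariant} of $y\in\pi_n(X)$, for $n\geq0$, is the class $h(y)\in\pi_n\DD^0(X)$ defined by
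$$
\tr\, h(y)=a^nN(y)-\Delta y .
$$
This is the non-equivariant version of the invariant in \cite[Section 1]{CR}.

The canonical $G$-map $\FF^0(X)\to NX$, with trivial action on the source, induces a map
$$
\nabla:P_k\wedge\FF^0(X)\to\DD^k(X).
$$
On the summand $P_k\wedge X$ it is induced by the diagonal, and we denote it there by $\Delta$. On $P_k\wedge\DD^0(X)$ it is the transfer for the diagonal subgroup of $G\times G$.

\begin{prop}\label{obstruction}
Let $y\in\pi_n(X)$ be represented by a map to $X$ from a closed framed $n$-manifold $M$. If $M$ embeds topologically in $\Rr^{n+k}$, with $k\geq0$, then $a^kh(y)$ lies in the image of $\Delta:\pi_n(P_k\wedge X)\to\pi_n\DD^k(X)$.
\end{prop}

\begin{proof}
By naturality we may take $X=M_+$. Let $F$ be the free $G$-complex $(M\times M)/\Delta(M)$. An embedding $\phi$ gives a $G$-map
$$
v:M\times M\to (n+k)L,\qquad v(p,p')=\phi(p)-\phi(p'),
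$$
which vanishes only on the diagonal. Deform the collapse map $(M\times M)_+\to F$ so that it sends a neighbourhood of the diagonal to the basepoint. Then $tv$, for $0\leq t\leq\infty$, gives a null-homotopy of its product with $a^{n+k}$.

So $a^{n+k}N(y)$ has zero image in $\pi_n(S^{kL}\wedge F)^G$, and so does $a^k\Delta y$. As $F$ is free, $a^kh(y)$ has zero image in $\pi_n(S^{kL}\wedge F)_{hG}$. This spectrum is the cofibre of $\Delta$.
\end{proof}

For a spectrum $B$, let $\epsilon:\Sigma^\infty\Omega^\infty B\to B$ be the evaluation.

\begin{prop}\label{goodwillie}
The map $\FF^0(\epsilon)\Delta:\Sigma^\infty\Omega^\infty B\to\FF^0(B)$ is $3r$-connected if $B$ is $r$-connective and $r\geq 1$. It is split surjective if $B$ is the suspension spectrum of a connected space.
\end{prop}

Both statements are standard. The functor $\FF^0$ is quadratic, and the map is an equivalence on linear parts and on the second derivative. So it is the quadratic Goodwillie approximation, whose connectivity is given in \cite[Section 3]{KleinModuli}. The second statement is the Snaith splitting; see \cite[Theorem B]{KleinHopf}.

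\section{The non-embedding theorem}

\begin{thm}[The non-embedding theorem]\label{main}
Let $d\geq 0$. For every sufficiently large power $m$ of $2$ there is a closed, smooth, parallelizable manifold $M$ of dimension $n=4m-d$ which has no topological embedding in $\Rr^{n+2m-35}$. It may be chosen $(m-w)$-connected, where $w$ depends only on $d$.
\end{thm}

\begin{cor}
For every constant $c$ there are, in infinitely many dimensions $n$, closed simply connected parallelizable $n$-manifolds which embed in no $\Rr^q$ with $q\leq 3n/2+c$.
\end{cor}

For $d\geq73$ the dimension $q=n+2m-35$ is in the range of the Haefliger--Hatcher--Quinn theorem as formulated in \cite[Section 3]{CR}. So we also obtain:

\begin{cor}
For $d\geq 73$ the manifold $M$ immerses in $\Rr^{n+1}$, but every immersion of $M$ in $\Rr^{n+2m-35}$ has non-zero fibrewise geometric Hopf invariant.
\end{cor}

We shall deduce these results from a homotopy-theoretic statement.

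\begin{thm}[Homotopy non-embedding theorem]\label{hmain}
Let $d\geq0$, let $m$ be a sufficiently large power of $2$, and put $n=4m-d$ and $k=2m-35$. There are an $(m-w)$-connected pointed space $X$, with $w$ depending only on $d$, and a class $\beta\in\pi_n\DD^0(X)$ such that $a^k\beta$ is not in the image of
$$
\nabla:\pi_n(P_k\wedge\FF^0(X))\to\pi_n\DD^k(X).
$$
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
Write $QX=\Omega^\infty\Sigma^\infty X$. By Proposition \ref{goodwillie} there is a class $y\in\pi_n(QX)$ with $\FF^0(\epsilon)\Delta y=\tr\,\beta$. Applying $\rho$ gives $\epsilon y=0$. Hence
$$
\tr\,\DD^0(\epsilon)h(y)=a^nN(\epsilon y)-\tr\,\beta=-\tr\,\beta ,
$$
and so $\DD^0(\epsilon)h(y)=-\beta$.

Represent $y$ by a closed framed manifold $M\to QX$. If $M$ were embedded in $\Rr^{n+k}$, then $a^kh(y)$ would be in the image of $\Delta$, by Proposition \ref{obstruction}. Applying $\DD^k(\epsilon)$, we would find $a^k\beta$ in the image of $\nabla$. So no representative of $y$ embeds in $\Rr^{n+k}$.

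By framed surgery we may make $M$ as connected as stated. A connected stably parallelizable manifold of dimension $n>7$ is parallelizable if its Euler characteristic (for $n$ even) or its mod $2$ semicharacteristic (for $n$ odd) vanishes \cite{BK}. The Euler characteristic is even. So either condition can be met by taking connected sums with products $S^p\times S^{n-p}$, with $p$ near $n/2$, and this does not change $y$.
\end{proof}

Theorem \ref{hmain} will be proved in Section 6. From now on $m$ is a power of $2$ and $m\geq16$.

\section{A class from projective space}

Let $A=\RP^m$, let $Z$ be its Spanier--Whitehead dual, and let $\xi\in\pi_0(Z\wedge A)$ be the duality class. The spectrum $Z$ has one cell in each dimension from $-m$ to $-1$. We write $U\in H^{-m}(Z)$ for its bottom class. By Atiyah duality there is a map $Z\to\Sigma P_{-m-1}$ of degree one on the bottom cell.

\begin{lem}\label{beta0}
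There is an essential class $\beta_0\in\pi_0\DD^0(Z\wedge A)$. Its stem is $2m-2$.
\end{lem}

\begin{proof}
Let $F$ be the free $G$-complex $NA/\Delta(A)$, and let
$$
\kappa\in\pi_0(NZ\wedge F)^G=\pi_0(NZ\wedge F)_{hG}
$$
be the image of $N(\xi)$. The interchange $\tau:NA\to NA$ is a $G$-map and agrees with the identity on the diagonal. The relative difference of $\tau$ and the identity is therefore a stable $G$-map $\bar\tau:F\to NA$. Put $\beta_0=(1\wedge\bar\tau)\kappa$.

The exact sequence of the pair $(NA,A)$ shows that $H^2(F_{hG})$ has order two and is generated by the coboundary $\delta x$. To compute $\bar\tau^*x^{(2)}$ in this group, restrict to $S^1\subset A$. There $F=G_+\wedge S^2$, and on either $2$-cell $\bar\tau$ is the difference of the two hemispheres of $S^1\wedge S^1$, which has degree $\pm1$. So $\bar\tau^*x^{(2)}$ is non-zero and equals $\delta x$.

Now apply Lemma \ref{boundary} to $NZ\wedge A\to NZ\wedge NA\to NZ\wedge F$. It shows that the boundary of $\kappa$ in $\pi_{-1}(\DD^0(Z)\wedge A)$ is $\pm(\partial\wedge1)\xi$. Using \eqref{singer} we get
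\begin{align*}
\langle a^{2m-2}U^{(2)}x^{(2)},\beta_0\rangle
&=\langle a^{2m-2}U^{(2)}\otimes x,(\partial\wedge1)\xi\rangle
=\langle\Sq^{m-1}U\otimes x,\xi\rangle\\
&=\langle U\otimes\chi(\Sq^{m-1})x,\xi\rangle
=\langle U\otimes x^m,\xi\rangle=1 . \qedhere
\end{align*}
\end{proof}

Next we shift $\beta_0$ by $2m$ copies of $L$ and remove the top cells of $Z$. Let $Z_1$ be the $(-12)$-skeleton of $Z$, and let $Y$ be the space $A\wedge P$.

\begin{prop}\label{beta2}
There is an essential class $\beta_2\in\pi_{2m+1}\DD^{2m+22}(Z_1\wedge Y)$.
\end{prop}

\begin{proof}
By Proposition \ref{mahowald} in the Appendix there is a Borel map
$$
\theta:S(2mL)_+\wedge S^{2m+1}\to S^{2mL}\wedge P ,
$$
with trivial action on $P$, under which $x$ pulls back to $1$ and $x^2$ to $0$. Compose it with the diagonal $P\to NP$. Then $x^{(2)}$ pulls back to $a$.

The cofibre of
$$
(S(2mL)_+\wedge N(Z\wedge A))_{hG}\to\DD^0(Z\wedge A)
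$$
is $\DD^{2m}(Z\wedge A)$, which is $2$-connective. So $\beta_0$ lifts to the source. Applying $\theta$ gives a class $\beta_1\in\pi_{2m+1}\DD^{2m}(Z\wedge Y)$ of stem $2m-3$, and
$$
\langle a^{2m-3}U^{(2)}x^{(2)}x^{(2)},\beta_1\rangle
=\langle a^{2m-2}U^{(2)}x^{(2)},\beta_0\rangle=1 .
$$

There is a cofibre sequence
$$
G_+\wedge Z_1\wedge(Z/Z_1)\to NZ/NZ_1\to N(Z/Z_1).
$$
The spectrum $\DD^{2m+20}((Z/Z_1)\wedge Y)$ is $(2m+2)$-connective. So the image of $a^{20}\beta_1$ in the homotopy orbits of $S^{(2m+20)L}\wedge(NZ/NZ_1)\wedge NY$ comes from the induced term, and is killed by $a$. It follows that $a^{22}\beta_1$ lifts to $Z_1\wedge Y$. We take $\beta_2$ to be a lift.
\end{proof}

\section{Division by the Euler class}

Fix $\ell\geq1$ and let $E=v_\ell^{-1}MU_{(2)}$. This is an $E_\infty$ ring spectrum \cite[VIII.2.2]{EKMM}. We shall use two facts about it.

First, $E$ has the Bousfield class of $K(0)\vee\dots\vee K(\ell)$ \cite[Theorem 2.1]{Ravenel}. So an $E$-local spectrum is contractible if it is $K(j)$-acyclic for every $j$ in the set
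$$
J=\{0,1,\dots,\ell\}.
$$
Second, localization with respect to $E$ is smashing \cite[Theorem 7.5.6]{RavenelBook}. So $E$-local spectra are closed under colimits and under smash product with any spectrum.

Let $\iota\in\pi_1(P)$ be the bottom cell. For $e\geq1$ put
$$
W=E\wedge(\Sigma^{-1}P)^{\wedge e},\qquad \gamma=1\wedge\iota^{\wedge e}\in\pi_0(W).
$$

\begin{thm}[The division theorem]\label{division}
Suppose that $e\leq\ell$ and $0\leq f\leq 2e-\ell$. Then there are finite spectra $W_0$ and $W_1$, maps
$$
\phi_1:W_1\to\FF^{-f}(W_0),\qquad \phi_0:W_0\to W ,
$$
and a class $\omega\in\pi_0\FF^{-f}(W_1)$ such that $\phi_0\rho\phi_1\rho(\omega)=\gamma$.
\end{thm}

Thus $\gamma$ lifts through $\rho:\FF^{-f}(W)\to W$, and the lift can itself be lifted in the same way. To prove this we find a property of $\gamma$ which yields a lift and which the lift inherits.

By an \emph{ad} we mean a cell complex $X$, either a space or an orthogonal spectrum, together with subcomplexes $X_j$ for $j\in J$. We put $X_I=\bigcap_{j\in I}X_j$ for $I\subseteq J$. By cofibrant replacement, any cubical diagram $I\mapsto X_I$ of spectra, or any map of such diagrams, is equivalent to one made of ads. The \emph{type} of a cell is the set of $j$ for which it lies in $X_j$. We write $X_{[I]}$ for the subquotient consisting of the cells of type $I$.

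The product of two ads is defined by
$$
(X\wedge X')_j=(X_j\wedge X')\cup(X\wedge X'_j),
$$
and similarly for cartesian products of spaces. The type of a product of two cells is the union of their types.

An ad, or cube, of spectra is \emph{admissible} if every $X_I$ is $E$-local and is $K(j)$-acyclic for all $j\in I$. It is equivalent to require the same of every $X_{[I]}$. Since $(X\wedge X')_{[I]}$ has a finite filtration with quotients $X_{[I']}\wedge X'_{[I'']}$, where $I'\cup I''=I$, a product of admissible ads is admissible.

Let $T$ be the cone on the discrete set $J$, made into an ad by $T_j=\{j\}$. In the product ad $T^s$, the subcomplex $(T^s)_I$ consists of the points having every element of $I$ among their coordinates. A cell of type $I$ has dimension at most $s-|I|$.

\begin{lem}\label{connectivity}
The space $(T^s)_I$ is $(s-|I|-1)$-connected.
\end{lem}

\begin{proof}
The statement is clear if $s=0$ or $I=\emptyset$. Otherwise put $c=s-|I|-1$. We have
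$$
(T^s)_I=\bigl((T^{s-1})_I\times T\bigr)\cup\bigcup_{j\in I}(T^{s-1})_{I-\{j\}}\times\{j\}.
$$
By induction on $s$, this is up to homotopy a union of $c$-connected spaces along a common $(c-1)$-connected subspace. So it is $c$-connected.
\end{proof}

\begin{defn}
A class $y\in\pi_0(X)$ \emph{has order $s$} if, after replacing $X$ by an equivalent spectrum, there are an admissible ad structure on $X$ and a map of ads $(T^s)_+\to X$ representing $y$.
\end{defn}

This makes sense because $T^s$ is contractible. The smash product of classes of orders $s$ and $s'$ has order $s+s'$.

\begin{lem}\label{orderone}
The class $1\wedge\iota\in\pi_0(E\wedge\Sigma^{-1}P)$ has order $1$.
\end{lem}

\begin{proof}
Put $X=E\wedge\Sigma^{-1}P$, and let $X_j$ be the fibre of $X\to L_{K(j)}X$. With $X_I=*$ for $|I|\geq2$, this is an admissible cube. A map of cubes $T_+\to X$ representing $1\wedge\iota$ amounts to a lift of $1\wedge\iota$ to each $X_j$. So it is enough to show that $\pi_1L_{K(j)}(BP\wedge P)=0$.

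For $j=0$ this is clear. For $j\geq1$ the spectrum is the homotopy limit of spectra $R\wedge P$, where
$$
R=v_j^{-1}BP/(2^{i_0},v_1^{i_1},\dots,v_{j-1}^{i_{j-1}}).
$$
Over $R_*$ the $2$-series is a unit times a monic polynomial whose lower coefficients are nilpotent. It therefore acts surjectively on $R_*(\Cc P^\infty)$. By the Gysin sequence the groups $R_*(P)$ are concentrated in even degrees, and the maps between them in the tower are surjective. So the limit has no homotopy in odd degrees.
\end{proof}

\begin{prop}\label{inherit}
Suppose that $e\leq\ell$ and $0\leq f\leq 2e-\ell$, and that $y\in\pi_0(X)$ has order $e$. Then there is a class $\tilde y\in\pi_0\FF^{-f}(X)$ of order $e$ with $\rho\tilde y=y$.
\end{prop}

\begin{proof}
Choose an admissible ad $X$ and a map of ads $g:(T^e)_+\to X$ representing $y$. The product ad $NX$ consists of $G$-subcomplexes. Each $(NX)_I$ has a finite filtration whose quotients are of two kinds:
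$$
G_+\wedge X_{[I']}\wedge X_{[I'']}\quad(I'\cup I''\supseteq I),
\qquad\quad N(X_{[I']})\quad(I'\supseteq I).
$$
By \eqref{seq}, the spectrum $(S^{-fL}\wedge(NX)_I)^G$ is therefore $E$-local and $K(j)$-acyclic for $j\in I$. For $I=J$ all the quotients are $G$-contractible. Hence
$$
\tilde X_I=\bigl(S^{-fL}\wedge (NX)_I/(NX)_J\bigr)^G
$$
is an admissible cube with $\tilde X_\emptyset\simeq\FF^{-f}(X)$.

Let $G$ act on $T^{2e}=T^e\times T^e$ by interchange. We construct a $G$-map
$$
\psi:T^e\times D(fL)\to T^{2e}
$$
with three properties:
\begin{itemize}
\item[(i)] $\psi(z,0)=(z,z)$;
\item[(ii)] $\psi(T^e\times S(fL))\subseteq(T^{2e})_J$;
\item[(iii)] $\psi((T^e)_I\times D(fL))\subseteq(T^{2e})_I$ for all $I$.
\end{itemize}
By Lemma \ref{connectivity} the space $(T^{2e})_J$ is $(2e-\ell-2)$-connected, and $S(fL)$ is a free complex of dimension $f-1\leq 2e-\ell-1$. So there is a $G$-map $S(fL)\to(T^{2e})_J$. We use it to define $\psi$ on $T^e\times S(fL)$, and we define $\psi$ on $T^e\times\{0\}$ by (i).

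The remaining cells are free. Each is the product of a cell of $T^e$, of some type $I$, with a cell of $D(fL)$. Its dimension is at most $e-|I|+f$, and this is at most $2e-|I|$ because $f\leq e$. Inductively its boundary is mapped into $(T^{2e})_I$, which is $(2e-|I|-1)$-connected. So $\psi$ extends over the cell with values in $(T^{2e})_I$.

Composing $\psi$ with $Ng$ gives compatible $G$-maps
$$
((T^e)_I)_+\wedge S^{fL}\to(NX)_I/(NX)_J .
$$
Their adjoints form a map of cubes $(T^e)_+\to\tilde X$. This represents a class $\tilde y$ of order $e$, and $\rho\tilde y=y$ by (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{division}]
By Lemma \ref{orderone}, the class $(1\wedge\iota)^{\wedge e}$ in $(E\wedge\Sigma^{-1}P)^{\wedge e}$ has order $e$. Apply Proposition \ref{inherit} twice, and then multiply the factors $E$ together. We obtain a class in $\pi_0\FF^{-f}(\FF^{-f}(W))$ which $\rho\rho$ sends to $\gamma$.

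Every spectrum is a filtered colimit of finite spectra, and $\FF^{-f}$ preserves filtered colimits. So this class comes from $\FF^{-f}(\FF^{-f}(W_0))$ for some finite $W_0\to W$. It then comes from $\FF^{-f}(W_1)$ for some finite $W_1\to\FF^{-f}(W_0)$.
\end{proof}

\section{A characteristic number}

Put $k_0=2m-1$, and let $\mu$ be the $G$-line bundle $\lambda\otimes L$ over $P$, where $G$ acts trivially on $P$. The sphere bundle $S(\mu)$ is $EG$. Over it $\mu$ is trivial and $\lambda=L$. There is a cofibre sequence of $G$-spectra
\begin{equation}\label{gysin}
P^{k_0\lambda-\mu}\longrightarrow P^{k_0\lambda}\xrightarrow{\ \pi^!\ }S(\mu)^{k_0\lambda}\xrightarrow{\ i\ }\Sigma P^{k_0\lambda-\mu},
\end{equation}
in which $\pi^!$ is the transfer of the double cover $S(\mu)\to P$. The diagonal of $P$ induces a $G$-map $\delta:P^{k_0\lambda+k_0\mu}\to NP_{k_0}$, which is the identity on fixed points.

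For any spectrum $A$ we have $\DD^{k_0}(A)=(S(\mu)^{k_0\lambda}\wedge NA)_{hG}$. Define
$$
\Theta:\pi_p\DD^{k_0}(A)\to MU_{p-1}\DD^{-2m}(P_{k_0}\wedge A)
$$
to be the Hurewicz map followed by the composition
\begin{align*}
MU_p\DD^{k_0}(A)&\xrightarrow{\ i\ }MU_{p-1}(P^{k_0\lambda-\mu}\wedge NA)_{hG}\\
&\xrightarrow{\ \cong\ }MU_{p-1}(S^{-2mL}\wedge P^{k_0\lambda+k_0\mu}\wedge NA)_{hG}\\
&\xrightarrow{\ \delta\ }MU_{p-1}\DD^{-2m}(P_{k_0}\wedge A).
\end{align*}
The middle map is the Thom isomorphism of the virtual complex bundle $m(\mu-L)\otimes\Cc$. The homomorphism $\Theta$ is natural for stable maps of $A$.

\begin{prop}[Vanishing]\label{vanishing}
Let $X'$ be a pointed space, let $c\geq0$ be even, and put $X=\Sigma^cX'$ and $k=k_0-c$. Suppose that $2m\leq p\leq 4m-2$. If
$$
z\in\pi_p\DD^{k_0}(X')=\pi_{p+c}\DD^k(X)
$$
lies in the image of $\nabla:\pi_{p+c}(P_k\wedge\FF^0(X))\to\pi_{p+c}\DD^k(X)$, then $\Theta(z)$ is divisible by $2$.
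\end{prop}

\begin{proof}
We treat the two summands of $\FF^0(X)$ in turn.

On $P_k\wedge\DD^0(X)$ the map $\nabla$ is the $c$-fold suspension of the transfer
$$
\pi^!:(P^{k\lambda+cL}\wedge NX')_{hG}\to(S(\mu)^{k\lambda+cL}\wedge NX')_{hG}=\DD^{k_0}(X').
$$
As $c$ is even, $c(\lambda-L)$ is a virtual complex bundle, and it is trivialized over $S(\mu)$. Its Thom isomorphism commutes with the transfer. So in $MU$-homology this map has the same image as the map induced by $\pi^!$ in \eqref{gysin}. That image is killed by $i$, and hence $\Theta$ vanishes on this summand.

On $P_k\wedge X$ the map $\nabla$ factors through the suspension of $\Delta:P_{k_0}\wedge X'\to\DD^{k_0}(X')$. So we may suppose that $z=\Delta y$. Since $p\leq 4m-2$, we may take $y$ in $\pi_p(B^{k_0\lambda}\wedge X')$, where $B=\RP^{2m-1}$. Consider the $G$-spectra
\begin{gather*}
Y_0=B^{k_0\lambda-\mu}\wedge X',\qquad
Y_1=S^{-2mL}\wedge B^{k_0\lambda+k_0\mu}\wedge X',\\
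Y_2=S^{-2mL}\wedge B^{k_0\lambda-\mu}\wedge X' .
\end{gather*}
Each has geometric fixed points $B^{k_0\lambda}\wedge X'$. So $y$ has a boundary $\partial_jy\in\pi_{p-1}(Y_j)_{hG}$ for $j=0,1,2$. We make three observations.

(a) We have $\partial_0y=\pm\, i(y)$. Here we identify $(S(\mu)^{k_0\lambda}\wedge X')_{hG}$, formed over $B$, with $B^{k_0\lambda}\wedge X'$. This follows from Lemma \ref{boundary}, applied to \eqref{gysin} over $B$ and to $y$ regarded as an equivariant class, because the Adams isomorphism is the adjoint of $\pi^!$.

(b) The map $\delta\wedge\Delta:Y_1\to S^{-2mL}\wedge N(P_{k_0}\wedge X')$ sends $\partial_1y$ to zero. Indeed, in the target $y$ equals $\rho(a^{p-2m}N(y))$, and $\partial\rho=0$.

(c) The Thom isomorphism takes $\partial_0y$ to $\partial_1y$ modulo $2MU_*(Y_1)_{hG}$. To see this, note that $\partial_0y$ and $\partial_1y$ are the images of $\partial_2y$ under the zero sections of $2mL$ and $2m\mu$. In $MU$-homology they correspond, under Thom isomorphisms, to the cap products of $\partial_2y$ with
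$$
c_1(L\otimes\Cc)^m\quad\text{and}\quad c_1(\mu\otimes\Cc)^m
$$
in $MU^{2m}(B\times BG)$. By the formal group law, $c_1(\mu\otimes\Cc)-c_1(L\otimes\Cc)$ is a multiple of $c_1(\lambda\otimes\Cc)$. The $m$-th power of this last class is zero, since $\dim B<2m$. As $m$ is a power of $2$, the two displayed classes are congruent modulo $2$.

By (a), $\Theta(\Delta y)$ is obtained from $\pm\partial_0y$ by applying the Thom isomorphism and then $\delta\wedge\Delta$. By (c) and (b) it is divisible by $2$.
\end{proof}

The solution of the Conner--Floyd conjecture states that the annihilator of the toral class $\iota^{\wedge\ell}\in BP_\ell(P^{\wedge\ell})$ is the ideal $(2,v_1,\dots,v_{\ell-1})$. It is due to Ravenel and Wilson \cite{RW} at odd primes; for the prime $2$ see \cite{Mitchell,JW}. In particular $\iota^{\wedge\ell}\neq0$ in $E_*(P^{\wedge\ell})$. Since $2\iota=0$, it follows that
\begin{equation}\label{toral}
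\iota^{\wedge(\ell-1)}\notin 2E_*(P^{\wedge(\ell-1)}).
\end{equation}

\begin{prop}[Detection]\label{detection}
Let $g=\ell-2\geq 2$, and let
$$
A=\Sigma^b P_{k_1}\wedge\dots\wedge P_{k_{g-1}},
$$
where $b,k_1,\dots,k_{g-1}$ are odd. Let $z\in\pi_p\DD^{k_0}(A)$ be essential of stem $g$, and let $z_E\in\pi_p\DD^{k_0}(A\wedge E)$ be its image under the unit of $E$. Then $\Theta(z_E)$ is not divisible by $2$.
\end{prop}

\begin{proof}
The $E_\infty$ structure gives a Borel map $NE\to E$, with trivial action on the target, which is compatible with the unit. Together with $MU\wedge E\to E$ it sends $\Theta(z_E)$ to the image of $\Theta(z)$ in $E_*\DD^{-2m}(P_{k_0}\wedge A)$. We show that this image is not divisible by $2$.

The diagonal $P\times BG\to(P\times P)_{hG}$ is, up to homotopy, a double cover over $BG$. Its covering involution exchanges $\lambda$ and $\mu$. For $k$ odd define a Borel map
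$$
\psi:NP_k\to P^{k\lambda+k\mu}\to P^{k\lambda+(k+1)\mu}\to\Sigma^{k+1}MU\wedge P_k ,
$$
with trivial action on the target. The first map is the transfer of this cover. The second is the zero section of $\mu$. The third is given by the Thom class of the complex bundle $(k+1)\mu$.

On homotopy orbits, $\psi$ pulls the bottom cohomology class back to $u^{(2)}t$, where $u$ is the bottom class of $P_k$ and $t$ is the transfer of $w_1(\mu)$. The restriction of $t$ to the diagonal is $w_1(\mu)+w_1(\lambda)=a$. Now $H^1((P\times P)_{hG})$ is spanned by $a$ and the transfer of $x\otimes1$ from $P\times P$. The latter class is killed by $a$ and vanishes on the diagonal. Thus
$$
t=a+\eta,\quad\text{where $a\eta=0$ and $\eta$ vanishes on the diagonal.}
$$

Apply $\psi$ to each of the $g$ factors $P_{k_0},\dots,P_{k_{g-1}}$. This gives a map $\Psi$ from $\DD^{-2m}(P_{k_0}\wedge A)$ to a suspension of
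$$
MU\wedge P_{b-2m}\wedge P_{k_0}\wedge\dots\wedge P_{k_{g-1}} .
$$
All the indices here are odd. By the Thom isomorphism the target is therefore a suspension of $MU\wedge P^{\wedge(g+1)}$, as an $MU$-module. Extend $\Psi$ to a map of $MU$-modules.

The bottom cell of the target lies $g$ dimensions above that of $\DD^{-2m}(P_{k_0}\wedge A)$. As $z$ has stem $g$, the class $\Psi\Theta(z)$ lies in the bottom group
$$
MU_{g+1}(P^{\wedge(g+1)})=\Zz/2 .
$$
This group is generated by the toral class and is detected by mod $2$ homology.

The bottom cohomology class pulls back under $\Psi$ to the square of the bottom class of $P_{k_0}\wedge A$, multiplied by $\prod_{j=0}^{g-1}(a+\eta_j)$. In the factor $P_{k_0}$ the map $\Theta$ passes through the diagonal $\delta$, which kills $\eta_0$. Moreover $a\prod_{j\geq1}(a+\eta_j)=a^g$. The maps in $\Theta$ preserve mod $2$ Thom classes. So $\Psi\Theta(z)$ is $\langle a^gu_A^{(2)},z\rangle$ times the toral class, where $u_A$ is the bottom class of $A$.

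This coefficient is $1$, because $z$ is essential. Since $g+1=\ell-1$, the result follows from \eqref{toral}.
\end{proof}

\section{Desuspension}

\begin{proof}[Proof of Theorem \ref{hmain}]
Given $d$, put
$$
e=d+29,\qquad \ell=e+6,\qquad f=e-6,\qquad g=e+4 .
$$
Then $f=2e-\ell$ and $g=\ell-2$. Choose $W_0$, $W_1$, $\phi_0$, $\phi_1$ and $\omega$ as in Theorem \ref{division}, and put
$$
\omega'=\FF^{-f}(\phi_0\rho\phi_1)\,\omega\in\pi_0\FF^{-f}(W).
$$
Since $\rho\omega'=\gamma=\rho N(\gamma)$, we have
\begin{equation}\label{agree}
a^{j+f}\omega'=a^jN(\gamma)\quad\text{for all large }j .
\end{equation}
All these choices are independent of $m$.

Let $Z'=\Sigma^{2m-6-e}Z_1$. Its cells lie in dimensions from $r=m-6-e$ to $2m-18-e=2r+f$. Put $p=4m-5-e$. After this suspension the class of Proposition \ref{beta2} becomes an essential class
$$
\beta_2\in\pi_p\DD^{e+28}(Z'\wedge Y).
$$

We first construct the space. The spectrum $\Sigma\DD^f(Z')$ is $(2r+f+1)$-connective, so $\partial:Z'\to\Sigma\DD^f(Z')$ is null. Hence $\rho:\FF^f(Z')\to Z'$ has a section. Put $B=Z'\wedge W_0$. The product of the section with $\phi_1$ is a map
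$$
Z'\wedge W_1\to\FF^f(Z')\wedge\FF^{-f}(W_0)\to\FF^0(B)
$$
whose composition with $\rho$ is $1\wedge\rho\phi_1$.

The dimension of $Z'\wedge W_1$ differs from $2m$, and the connectivity of $B$ differs from $m$, by amounts depending only on $d$. For large $m$, Proposition \ref{goodwillie} therefore lifts this map to a stable map
$$
\phi:Z'\wedge W_1\to\Omega^\infty B,\qquad \epsilon\phi=1\wedge\rho\phi_1 .
$$
Define
$$
X'=\Omega^\infty B\wedge Y,\qquad X=\Sigma^{34}X' .
$$
The space $X$ has the stated connectivity.

Since $e+28-f=34$, the product $\beta_2\cdot\omega$ lies in $\pi_p\DD^{34}(Z'\wedge W_1\wedge Y)$. Its image under $\phi\wedge1$ is a class
$$
\beta\in\pi_p\DD^{34}(X')=\pi_{p+34}\DD^0(X),
$$
and $p+34=4m-d=n$.

Suppose that $a^k\beta$ is in the image of $\nabla$, where $k=2m-35=k_0-34$. For large $m$ we have $2m\leq p\leq4m-2$. So Proposition \ref{vanishing}, with $c=34$, shows that $\Theta(a^k\beta)$ is divisible by $2$. By naturality the same holds after applying the stable map
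$$
X'\xrightarrow{\ \epsilon\wedge1\ }Z'\wedge W_0\wedge Y\xrightarrow{\ 1\wedge\phi_0\wedge1\ }Z'\wedge W\wedge Y\longrightarrow A\wedge E ,
$$
where now
$$
A=\Sigma^{2m-5-2e}P_{-m-1}\wedge P^{\wedge(e+2)} .
$$
The last arrow is given by the maps $Z_1\to Z\to\Sigma P_{-m-1}$ and $\RP^m\to P$. The spectrum $A$ is of the form required in Proposition \ref{detection}: it has $e+3=g-1$ factors, and all its indices are odd.

The image of $a^k\beta$ in $\pi_p\DD^{k_0}(Z'\wedge W\wedge Y)$ is $a^k(\beta_2\cdot\omega')$. For large $m$ this equals $(a^{k-f}\beta_2)\cdot N(\gamma)$, by \eqref{agree}. The class $a^{k-f}\beta_2\in\pi_p\DD^{k_0}(Z'\wedge Y)$ is essential, and its stem is
$$
p-k_0-2(r+2)=e+4=g .
$$
As $\gamma$ is the product of the unit of $E$ with the bottom cell of $(\Sigma^{-1}P)^{\wedge e}$, the image of $a^k\beta$ in $\pi_p\DD^{k_0}(A\wedge E)$ has the form $z_E$, with $z$ essential of stem $g$. This contradicts Proposition \ref{detection}.
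\end{proof}

\begin{rem}
The spectra $W_0$ and $W_1$ were obtained by compactness, so the proof gives no explicit lower bound for $m$ in terms of $d$. It shows that the excess of the embedding dimension over $3n/2$ is unbounded. It does not decide whether that excess is $o(n)$. We have made no attempt to optimize the constant $35$.
\end{rem}

\section{Appendix: Mahowald's classes}

The result below is a form of the known fact that Mahowald's elements $\eta_j$ factor through the double transfer; compare \cite{Minami,HK}. We work at the prime $2$.

\begin{prop}\label{mahowald}
Let $2m=2^j$ with $j\geq4$. There is a Borel map
$$
\theta:S(2mL)_+\wedge S^{2m+1}\to S^{2mL}\wedge P ,
$$
with trivial action on $P$, such that on homotopy orbits $\theta^*x=1$ and $\theta^*x^2=0$, suspensions and Thom classes being suppressed.
\end{prop}

\begin{proof}
Let $K$ be the Snaith summand of $\Omega^2S^9$ of weight $2^{j-3}$. It is a connected complex of dimension $2m-1$, and $H^{2m-1}(K)=\Zz/2$. We use three published results.

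(1) There is a stable map $K\to S^0$ such that $\Sq^{2m}$ is non-zero on the bottom class of its mapping cone \cite[Theorem 2]{Mahowald}.

(2) The spectrum $K$ is the $(7\cdot2^{j-3})$-fold suspension of the Brown--Gitler spectrum $B(2^{j-4})$ \cite{BP}.

(3) For any space $X$, the map $B(i)_q(X)\to H_q(X)$ is surjective when $q\leq 2i+1$ \cite{BG}.

By the Kahn--Priddy theorem \cite{KP}, the map in (1) lifts to a stable map $\alpha:K\to P$. The condition on $\Sq^{2m}$ forces $\alpha^*x^{2m-1}\neq0$.

By (2) and (3) there is a class $y\in\pi_{2m}(K\wedge P)$ whose adjoint, a map from the $2m$-fold suspension of the dual of $K$ to $P$, is non-zero on $x^{2^{j-3}}$. This class is obtained from $x$ by a Steenrod operation, so the adjoint is also non-zero on $x$. Hence $y$ pairs non-trivially with the product of the top class of $K$ and $x$. It follows that $(\alpha\wedge1)y\in\pi_{2m}(P\wedge P)$ pairs non-trivially with $x^{2m-1}\otimes x$.

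For reasons of connectivity this class lifts to $\RP^{2m-1}_+\wedge P$. By Atiyah duality it gives a map
$$
\Sigma^{2m+1}(\RP^{2m-1})^{-2m\lambda}\to P
$$
under which $x$ pulls back to the Thom class. Then $x^2=\Sq^1x$ pulls back to zero, because $w_1(-2m\lambda)=0$. The source is the orbit spectrum of $S(2mL)_+\wedge S^{2m+1}\wedge S^{-2mL}$, so this map determines $\theta$.
\end{proof}

\end{document}
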